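\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\F}{\mathbb F}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\cS}{\mathcal S}

\title{Maliciously secure computation of all Boolean circuits\\ with constant computational overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We show that a constant number of parties can evaluate any Boolean circuit of size $S$, with security against malicious coalitions and error negligible in $\lambda$, so that each party is itself a Boolean circuit of size $O(S)+\poly(\lambda)$. We assume oblivious transfer and the hardness of sparse learning parity with noise (LPN). Under these assumptions, this answers a question left open by Ishai, Kushilevitz, Ostrovsky and Sahai in 2008. From sparse LPN alone we also obtain zero-knowledge proofs for circuit satisfiability of the same cost, with exponentially small soundness error.

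The wires of the circuit are masked with sparse LPN samples. An alleged evaluation is then correct exactly when a system of local quadratic equations holds. We test the whole system through its syndrome under a sparse parity-check matrix. This syndrome is a short list of quadratic polynomials in the LPN secrets, plus a correction from the few noisy wires. After a linear amount of unprotected work, what remains is sublinear and can be handed to a generic protocol.
\end{abstract}

\section{Introduction}

General protocols for secure computation usually pay for each gate a price that grows with the security parameter $\lambda$. Ishai, Kushilevitz, Ostrovsky and Sahai~\cite{IKOS08} asked whether this price can be a constant.

\begin{definition}[Constant overhead]
A protocol for evaluating Boolean circuits has \emph{constant overhead} if, for a circuit of size $S$, each party is implemented by a fan-in 2 Boolean circuit of size $O(S)+\poly(\lambda)$. The constant and the polynomial may not depend on the circuit.
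\end{definition}

They achieved constant overhead for semi-honest parties, and left the malicious case open. Fifteen years later, Boyle et al.~\cite{BCG23} called this a central open question of the area, and solved it for the task of generating many oblivious transfers (OTs). The question also motivates work in coding theory. Brehm and Resch~\cite{BR25}, who construct linear-time encodable good codes with linear-time encodable good duals, propose fast codes with multiplicative structure as a route to it.

We look for a protocol with the following properties.
\begin{itemize}
\item It handles every Boolean circuit, however irregular its wiring.
\item It tolerates malicious behaviour by all parties but one, with negligible error.
\item It has constant overhead, with no trusted setup and no uncounted preprocessing phase.
\end{itemize}

\subsection{Our results}

We use the following assumption, which goes back to Alekhnovich~\cite{Ale03}. Variants of it underlie much of the work on constant overhead~\cite{ADI17,AK23,BCG23}.

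\begin{assumption}[Sparse LPN]\label{as:lpn}
There are constants $d\in\mathbb N$ and $\theta\in(0,1/2]$, and for each $M$ a binary matrix $A_M$ with $M$ rows, $k(M):=\lceil M^{1-\theta}\rceil$ columns and at most $d$ ones per row, such that the following holds. For uniform $z$ and $e\sim\Ber(M^{-\theta})^M$, circuits of size $M^{O(1)}$ distinguish $A_Mz+e$ from uniform with advantage $M^{-\omega(1)}$.
\end{assumption}

This holds as soon as sparse LPN in dimension $k$ is hard with $k^{1+\alpha}$ samples and noise rate $k^{-\beta}$, for \emph{some} $\alpha,\beta>0$ and \emph{some} family of matrices. Indeed, one can delete rows, add zero columns and add noise. For the same reason we may take $\theta$ rational.

\begin{theorem}[Informal]\label{thm:informal}
Assume sparse LPN and OT. Then any constant number of parties can evaluate any Boolean circuit with constant overhead and with security against malicious coalitions.
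\end{theorem}

\begin{theorem}[Informal]\label{thm:zk-informal}
Assume sparse LPN. Then Boolean circuit satisfiability has zero-knowledge proofs with constant overhead and soundness error $O(2^{-\lambda})$.
\end{theorem}

The formal statements are Theorems~\ref{thm:main} and~\ref{thm:zk}. OT is necessary for Theorem~\ref{thm:informal}, and we make no demand on its efficiency beyond polynomial time. The results are asymptotic: our constants and additive polynomials are large.

The difficulty is that a cheater may flip a single wire, and must be caught except with negligible probability. Authenticating each wire costs a superconstant number of gates. We instead arrange that all wire masks are determined by short seeds in a nearly linear way. A trusted party of \emph{sublinear} size, which knows the seeds, can then verify the whole computation with a little help from the others. Since it is sublinear, we can afford to emulate it with an expensive protocol. We do not need or construct fast codes with the multiplication property.

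\subsection{Related work}

The semi-honest protocol of~\cite{IKOS08} assumes OT and a pseudorandom generator (PRG) in $\mathrm{NC}^0$ with polynomial stretch. For malicious parties and general Boolean circuits, the best overhead we know of is polylogarithmic, due to Damg{\aa}rd, Ishai and Kr{\o}igaard~\cite{DIK10}. The closest result to ours is that of Boyle et al.~\cite{BCG23}. They realize many bit OTs with constant overhead from OT, a variant of sparse LPN, and a correlation-robust local PRG. Theorem~\ref{thm:informal} covers all circuits and does not use the last of these assumptions.

Constant overhead is also known in other models. Over large fields, counting field operations, there are such zero-knowledge proofs~\cite{BCG17} and two-party protocols~\cite{ADI17,AK23}. Damg{\aa}rd and Zakarias~\cite{DZ13} obtain it for many parties, given trusted preprocessing. For Boolean circuits with regular structure, Ron-Zewi and Rothblum~\cite{RR22} give succinct arguments with linear-size provers and constant soundness error. Holmgren and Rothblum~\cite{HR22} reach error $2^{-\lambda}$ with overhead $\mathrm{polylog}(\lambda)$. Our proofs are not succinct.

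Several of our ingredients are borrowed. Evaluation on masked wires is due to Beaver~\cite{Bea91}. Verifying it with the help of a sublinear dealer appears in~\cite{BGIN22}, where the resource being saved is correlated randomness. Splitting a computation on LPN samples into a low-degree part and a sparse correction is an idea of Jain, Lin and Sahai~\cite{JLS21}. Sparse LPN has been used to share products in~\cite{DIJL23,HR25}. Section~\ref{sec:products} combines these ideas with distributed point functions~\cite{GI14}, whose correction words we find by solving a linear system as in~\cite{BGH25}. The row-and-column test of Section~\ref{sec:lookup} is familiar from~\cite{AHIV17,BCG17}, and Lemma~\ref{lem:table} combines Lupanov's method~\cite{Lup58} with Reed--Muller batch codes~\cite{IKOS04}. Our main contribution is the test of Section~\ref{sec:check}, which verifies an arbitrarily wired computation at constant cost per gate.

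\subsection{Future directions}

We do not know whether sparse LPN can be replaced by an arbitrary $\mathrm{NC}^0$ PRG of polynomial stretch, or be removed when ideal OT is available. Our overhead also grows with the number of parties, and it would be interesting to make the cost per party independent of that number.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the model and defines our masks. Section~\ref{sec:strategy} states the main theorem and reduces it to a protocol with a small trusted party. Sections~\ref{sec:check} and~\ref{sec:protocol} build that protocol, and Section~\ref{sec:zk} treats zero knowledge. The proofs of four circuit constructions are deferred to Appendix~\ref{sec:deferred}.

\section{Preliminaries}\label{sec:prelim}

Vectors and matrices are over $\F_2$, and $X_T$ denotes the rows of $X$ indexed by $T$. As in~\cite{IKOS08,BR25}, cost is the size of a fan-in 2 Boolean circuit. The entire computation of a party is one such circuit, and its size includes inputs, outputs, messages and random bits.

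The number of parties $P\ge2$ is a constant, and they communicate over synchronous secure channels. \emph{Secure} means computationally secure with (selective) abort, in the stand-alone simulation sense~\cite{Gol04}, against a malicious adversary that statically corrupts up to $P-1$ parties. Adversaries and distinguishers are non-uniform and of size polynomial in $\lambda$.

A \emph{referee} is an additional incorruptible party. It is called a constant number of times, keeps state between calls, and exchanges private messages with the parties. As usual, the adversary may withhold its answers from honest parties. A party that misses an expected message aborts.

We use the following known results.

\begin{theorem}[Spielman~\cite{Spi96}]\label{thm:spielman}
There are constants $a\in\mathbb N$ and $\delta\in(0,1)$ and explicit injective linear maps $\Enc:\F_2^b\to\F_2^{ab}$, for all $b$, with relative distance at least $\delta$ and circuits of size $O(b)$.
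\end{theorem}

\begin{theorem}[Generic protocols]\label{thm:generic}
\leavevmode
\begin{enumerate}
\item Assume OT. In a secure protocol, a referee of size $s$ can be emulated by the parties, preserving security, with $s\cdot\poly(\lambda)$ additional gates each~\cite{GMW87,Gol04,CGT95,BDOZ11}.
\item Assume one-way functions. There is a bit commitment of size $\poly(\lambda)$ which is computationally hiding, and is perfectly binding except with probability $2^{-\lambda}$ over a reusable first message of the receiver~\cite{Nao91}. Satisfiability of a circuit of size $s$, some of whose inputs are public, has an auxiliary-input zero-knowledge proof with perfect completeness, soundness error $2^{-\lambda}$, and prover and verifier of size $s\cdot\poly(\lambda)$~\cite{IKOS07}.
\end{enumerate}
\end{theorem}

In the first part, composition and stateful functionalities are treated in~\cite{Gol04}. The cost is linear in $s$ because the protocols of~\cite{CGT95,BDOZ11} proceed gate by gate.

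We also use a sampling fact. Split a set into intervals of length $L$ and draw one uniform point from each. A fixed subset of size $w$, with $w_j$ points in interval $j$, is missed with probability
\begin{equation}\label{eq:miss}
\prod_j(1-w_j/L)\le \exp(-w/L).
\end{equation}

\subsection{Parameters and lists}

The number of wires $N$ will be a power of two with $\lambda^\kappa\le N\le\lambda^{O(1)}$, where $\kappa$ is a constant. We take $\lambda$ large, so that $\log N\le\lambda$. Let
\begin{itemize}
\item $b$ be the largest power of two with $b\le N^{\theta/20}$, and $B:=b^2$;
\item $h$ be the least power of two with $h\ge4\lambda/\delta$.
\end{itemize}
From now on, hidden constants and the polynomials written $\poly(\lambda)$ depend only on $d,\theta,P$. We will use finitely many inequalities of the form $\poly(\lambda)\le N^\gamma$, where neither the polynomial nor the constant $\gamma>0$ depends on $\kappa$. We fix $\kappa$ last, so that all of them hold. A circuit is \emph{small} if its size is at most $Nb^{-\theta}\poly(\lambda)$. In particular, small circuits have size $O(N)$.

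A \emph{list} is a fixed number of slots, each blank or holding $\poly(\lambda)$ bits. Using sorting networks, lists with $t\le N^{O(1)}$ slots in total can be sorted, cleared of duplicates, summed by key, or joined on a key with $t\cdot\poly(\lambda)$ gates.

Split $[N]$ into \emph{blocks} of $B$ consecutive positions, each viewed as a $b\times b$ array. A vector in $\F_2^N$ is \emph{light} if it has at most $h$ ones in every block. The \emph{list of} a light vector gives the positions of its ones, using $h$ slots per block. All the list operations above are small on lists with $O(hN/B)$ slots.

\subsection{Sparse LPN matrices}

\begin{lemma}\label{lem:dual}
For large $M$, every set of at most $M^\theta/4$ rows of $A_M$ is linearly independent.
\end{lemma}
\begin{proof}
Suppose that a nonempty set of at most $M^\theta/4$ rows sums to zero. The corresponding parity of $A_Mz+e$ is then zero with probability at least $3/4$. By Assumption~\ref{as:lpn}, this happens for only finitely many $M$.
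\end{proof}

This dual distance lets us move $h$ rows in or out of a matrix without paying a factor $h$.

\begin{lemma}\label{lem:rows}
Let $\lfloor b^{\theta/2}\rfloor\le\ell\le N$. Below, $T\subseteq[\ell]$ is an input given as a list of at most $h$ indices, and $X\in\F_2^{\ell\times\ell}$.
\begin{enumerate}
\item Given $T$ and $X_T$, a circuit of size $\ell^{2-\theta}\poly(\lambda)$ samples a uniform solution $Y\in\F_2^{k(\ell)\times\ell}$ of $(A_\ell Y)_T=X_T$.
\item Given $T$ and $X_T$, a deterministic circuit of size $O(\ell^2)$ outputs the matrix that agrees with $X$ on the rows in $T$ and is zero elsewhere.
\item Given $T$ and $X$, a circuit of size $O(\ell^2)$ outputs $X_T$. Consequently, a light vector can be converted to its list with $O(N)$ gates.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:prg}
For $b\le M\le N$, a circuit of size $O(M)$ samples $\Ber(M^{-\theta})^M$, up to negligible statistical distance, from $M^{1-\theta}\poly(\lambda)$ random bits. Hence there is a PRG $G$ of size $O(b)$ that stretches $b^{1-\theta}\poly(\lambda)$ bits to $b$ bits.
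\end{lemma}

\subsection{Our masks}\label{sec:masks}

We first put the circuit in a normal form. Its wires are numbered by $[N]$. Each wire $w$ is either an input wire or a NAND gate with value $x_w=1+x_ux_v$, where $u=u(w)$ and $v=v(w)$ are earlier wires. Each wire is read by at most two gates. Output wires are gates that no gate reads. Every input and output wire has one party as its \emph{owner}. Using trees of double negations for fan-out and dummy gates for padding, a circuit of size $S$ takes this form with $N=O(S+\lambda^\kappa)$.

Let $\cS$ consist of the blocks and, for each block, the set of wires read by the gates in that block. Each set in $\cS$ has size at most $2B$, and each wire lies in at most three of them.

\begin{proposition}\label{prop:masks}
There is a matrix $A\in\F_2^{N\times n}$ with $n\le N^{1/4}$, and a circuit of size $O(N)$ that samples $(z,e)\in\F_2^n\times\F_2^N$, such that:
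\begin{enumerate}
\item $A$ has $O(1)$ ones per row, and any $B$ of its rows are linearly independent;
\item $e$ always has at most $\lambda$ ones in each set of $\cS$, and in particular is light;
\item $Az+e$ is pseudorandom.
\end{enumerate}
\end{proposition}

A \emph{seed} consists of any $z\in\F_2^n$ and the list of any light vector $e$. Party $i$ will have a seed $(z_i,e_i)$, and we write
\[
r_i:=Az_i+e_i,\qquad r:=(r_1,\dots,r_P),\qquad \mu:=r_1+\dots+r_P .
\]
The coordinates of $r_i$ are $r_{i,w}$. The \emph{mask} of wire $w$ is $\mu_w$.

\section{Proof strategy}\label{sec:strategy}

The precise form of Theorem~\ref{thm:informal} is the following.

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{as:lpn} holds and that OT exists. For every constant $P\ge2$ there are a constant $c$ and a polynomial $p$ with the following property. Every $P$-party functionality computed by Boolean circuits of size $S\le\lambda^{O(1)}$ has a secure protocol in which, for all large $\lambda$, each party is a circuit of size at most $cS+p(\lambda)$. These circuits can be constructed in deterministic polynomial time from the given circuit and the matrices $A_M$.
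\end{theorem}

The parties will compute the masked values $m_w=x_w+\mu_w$ in public. Before any output is unmasked, they must verify that
\begin{equation}\label{eq:gate}
Q_w(r):=(m_w+\mu_w)+1+(m_u+\mu_u)(m_v+\mu_v)
\end{equation}
vanishes at every gate $w$. Let $q$ be the vector of these values. A referee knows all the seeds, but is too small to read $m$ or even the circuit.

If $q$ has more than $B$ ones, a sublinear number of spot checks finds one. If $q$ is nonzero with at most $B$ ones, then $A^\top q\ne0$. So it remains to compute this syndrome. Let $q^0$ be what $q$ would be, for the same $m$, if all noise vectors $e_i$ were zero. Then
\begin{equation}\label{eq:split}
A^\top q=\underbrace{A^\top q^0}_{(*)}+\underbrace{A^\top(q+q^0)}_{(**)} .
\end{equation}
The term $(*)$ consists of $n$ quadratic polynomials in $z_1,\dots,z_P$. They have only $O(N^{3/4})$ coefficients, and since $A$ is sparse, anyone can compute these from $m$ with $O(N)$ gates. The term $(**)$ involves only the gates that touch a noisy wire. There are few of them, but their positions are secret. The party that chose the noise tells the referee what the circuit and $m$ look like there, and the other parties help to verify this without learning the positions.

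\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that the circuit is deterministic, by replacing each random bit with a sum of $P$ input bits, one per party. Put it in normal form, with $N=O(S+\lambda^\kappa)$. Theorem~\ref{thm:protocol} gives a secure protocol with parties of size $O(N)$ and a small referee. By Theorem~\ref{thm:generic}, emulating the referee costs $Nb^{-\theta}\poly(\lambda)=O(N)$ further gates. Every construction below is deterministic and takes polynomial time given the matrices $A_M$.
\end{proof}

\section{Checking local constraints with a small referee}\label{sec:check}

We first let the referee read a large table at secret positions. We then use this to evaluate~\eqref{eq:split}.

\subsection{Reading a table at secret positions}\label{sec:lookup}

A \emph{table} has $N$ records. Each record has a \emph{fixed part} of $O(\log N)$ bits, known when the parties' circuits are built, and a \emph{label} of $O(1)$ bits, known only at run time. Each party holds its own copy of the labels. These copies may differ, since a cheater can send different messages to different parties.

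The fixed parts describe wiring and have $\Theta(N\log N)$ bits in all, so no party can afford to write them out. They can nevertheless be queried at constant cost per record.

\begin{lemma}\label{lem:table}
For every fixed array of $O(b)$ entries of $O(\log N)$ bits each, there is a circuit of size $O(b)$ that takes $h$ indices and returns the corresponding entries.
\end{lemma}

\begin{theorem}[Lookup]\label{thm:lookup}
Suppose that the referee holds the list of a light vector $e$, and that party $i$, if honest, holds it too. There is a protocol with parties of size $O(N)$ and a small referee who sends only public coins. At its end the referee either rejects or holds a record for each position in $\supp(e)$. Moreover:
\begin{enumerate}
\item If all parties are honest and have the same labels, the referee obtains the correct records for every choice of coins.
\item If some party is honest, then except with probability $O(2^{-\lambda})$, either the referee rejects, or the honest parties have the same labels and the referee's records are correct.
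\item Whether the referee rejects is efficiently computable from the coins, the honest parties' labels, the corrupt parties' messages and, only if $i$ is corrupt, the vector $e$.
\end{enumerate}
\end{theorem}

\begin{proof}
We treat all blocks in parallel. Let $X$ be the $b\times b$ array of records in a block, padded to a common length. Let $\hat X$ be the $b\times ab$ array obtained by applying $\Enc$ to each row, separately for each bit of the records.
\begin{enumerate}
\item[(a)] Party $i$ sends the referee, in order, the at most $h$ rows of $X$ that meet $\supp(e)$.
\item[(b)] The referee splits $[ab]$ into $h$ equal intervals and announces a uniform index from each.
\item[(c)] Every party sends the referee these $h$ columns of $\hat X$.
\item[(d)] The referee encodes the rows from (a). It rejects unless all parties sent the same columns and the encoded rows agree with them. Otherwise it reads the records from the rows.
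\end{enumerate}

Property 1 is clear. For property 2, suppose that two honest parties have different labels, or that a row sent in (a) differs from an honest party's row. This discrepancy is fixed before (b), and after encoding it affects at least $\delta ab$ columns. By~\eqref{eq:miss}, it is missed with probability at most $\exp(-\delta h)\le2^{-\lambda}$.

For property 3, the columns sent by honest parties depend only on their labels and the coins. If the parties' columns differ, the referee rejects. If they agree and $i$ is honest, its rows agree with its own columns whatever $e$ is. If $i$ is corrupt, everything used in (d) is among the given data.

It remains to count gates per block. For the fixed parts, apply Lemma~\ref{lem:table} to each column of $X$ in (a), and to each row of $\hat X$ in (c). The encoding of the fixed parts is done when the circuit is built. For the labels, use Lemma~\ref{lem:rows}(3) in (a). In (c), encode the labels by Theorem~\ref{thm:spielman}, and use a multiplexer of size $O(b/h)$ for each row and interval. Each party thus uses $O(b^2)$ gates per block. The referee uses $b\cdot\poly(\lambda)$ gates per block, so it is small.
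\end{proof}

\subsection{Testing all constraints at once}

A \emph{constraint system} has $N$ constraints. Constraint $g$ has a fixed \emph{scope} of $O(1)$ coordinates of $r$, and each coordinate lies in $O(1)$ scopes. It also has a label of $O(1)$ bits, which includes the coefficients of a polynomial $Q_g$ of degree at most two in its scope. As before, each party has its own copy of the labels.

\begin{theorem}[Check]\label{thm:check}
Suppose that the referee holds an arbitrary seed for each party, and that each honest party holds its own. There is a protocol with parties of size $O(N)$ and a small referee, who sends only public coins and a final verdict, such that:
\begin{enumerate}
\item If all parties are honest and have the same labels, and $Q_g(r)=0$ for all $g$, then the referee accepts for every choice of coins.
\item If some party is honest, then except with probability $O(2^{-\lambda})$,
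\begin{equation}\label{eq:ideal}
\text{the referee accepts}\iff V\text{ holds and }Q_g(r)=0\text{ for all }g .
\end{equation}
Here $V$ is a condition which implies that the honest parties have the same labels, and $Q_g$ refers to those labels. It is efficiently computable from the coins, the honest parties' labels, and the corrupt parties' messages and seeds.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $q_g:=Q_g(r)$ and $q^0_g:=Q_g(Az_1,\dots,Az_P)$. The \emph{description} of constraint $g$ consists of its label and a fixed part. The fixed part contains $g$, the row $A_g$, the scope, and the row $A_w$ for each $r_{i,w}$ in the scope. Rows are written by listing their ones, so this takes $O(\log N)$ bits. The protocol is as follows.
\begin{enumerate}
\item[(a)] Every party regards the $n$ entries of $A^\top q^0$ as polynomials in the unknowns $z_1,\dots,z_P$, and sends their coefficients to the referee.
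\item[(b)] For each $i$, run a lookup at $\supp(e_i)$ with party $i$. Record $w$ of the table holds the descriptions of all constraints whose scope contains $r_{i,w}$.
\item[(c)] The referee splits $[N]$ into intervals of length $B/h$ and announces a uniform constraint from each. These form a light vector. Run a lookup at these positions with party 1, in the table whose record $g$ is the description of $g$.
\item[(d)] The referee accepts if no lookup rejected, all messages in (a) agree, $q_g=0$ for every $g$ chosen in (c), and $A^\top q=0$.
\end{enumerate}

\emph{Computing $(*)$.} Since $A$ is sparse, only $O(1)$ monomials can occur in $q_g^0$. This set of monomials does not depend on the label, and their coefficients are computed from the label with $O(1)$ gates. A party keeps one running sum for each pair consisting of a column of $A$ and a monomial. Since $A_g$ has $O(1)$ ones, constraint $g$ contributes to $O(1)$ sums, which are known in advance. So (a) takes $O(N)$ gates. There are at most $n(Pn+1)^2=O(N^{3/4})$ coefficients, and a small circuit evaluates the polynomials at the true $z_1,\dots,z_P$.

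\emph{Computing $(**)$.} We have $q_g=q^0_g$ unless the scope of $g$ contains some $r_{i,w}$ with $w\in\supp(e_i)$. All such $g$ are retrieved in (b). The referee removes duplicates among these $O(hN/B)$ descriptions. By joining with the vectors $z_i$ and the lists of the $e_i$, it obtains $A_wz_i$ and $e_{i,w}$ for each coordinate in their scopes. It then computes $q_g+q_g^0$ for each of them, and sums the vectors $(q_g+q_g^0)A_g^\top$ by key. The values $q_g$ for (c) are found in the same way. All lists have $O(hN/B+n)$ slots, so the referee is small.

\emph{Analysis.} Property 1 follows from Theorem~\ref{thm:lookup}(1). Let $V$ say that the honest parties have the same labels, no lookup rejects, and the messages in (a) agree. By Theorem~\ref{thm:lookup}(3), $V$ is computable as claimed.

Discard the event, of probability $O(2^{-\lambda})$, that Theorem~\ref{thm:lookup}(2) fails in some lookup. The table in (c) contains all labels, so acceptance implies $V$. If $V$ holds, the retrieved descriptions are correct. So are the polynomials in (a), since an honest party sent them. The referee therefore computes the true values in (d), and it accepts if $q=0$. If $q$ has between $1$ and $B$ ones, then $A^\top q\ne0$ by Proposition~\ref{prop:masks}(1). If $q$ has more than $B$ ones, then by~\eqref{eq:miss} step (c) misses all of them with probability at most $\exp(-h)$.
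\end{proof}

\section{Evaluating the circuit}\label{sec:protocol}

To evaluate a gate on masked values, the parties need additive shares of $\mu_u\mu_v$. We show that a small referee can supply these in compressed form, and then give the protocol.

\subsection{Sharing products of masks}\label{sec:products}

Define $\pi^{ij}\in\F_2^N$ by $\pi^{ij}_w:=r_{i,u(w)}\,r_{j,v(w)}$ at gates, and $\pi^{ij}_w:=0$ at input wires. Party $i$ \emph{affects} a gate if that gate reads a wire in $\supp(e_i)$. By Proposition~\ref{prop:masks}(2), an honest party affects at most $2\lambda$ gates in each block.

\begin{lemma}\label{lem:products}
Let parties $i\neq j$ each affect at most $2\lambda$ gates per block. Suppose that the referee holds their seeds and, for every gate $w$ they affect, the tuple $(w,u,v,A_u,A_v)$. Then a small circuit samples keys $K,K'$ such that
\[
\Exp(K)+\Exp(K')=\pi^{ij},
\]
where $\Exp$ is a fixed circuit of size $O(N)$. For any fixed seeds, each of $K$, $K'$ and $\Exp(K)$ is on its own pseudorandom.
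\end{lemma}

\begin{proof}
At each gate write $\pi^{ij}_w=A_u(z_iz_j^\top)A_v^\top+\varepsilon_w$, and put $\varepsilon_w=0$ at input wires. The vector $\varepsilon$ vanishes outside the affected gates. It is therefore light, and the referee computes its list by joins and sorting.

To share the first term, put a uniform $Z\in\F_2^{n\times n}$ in $K$, and put $Z+z_iz_j^\top$ in $K'$. The values $A_uZA_v^\top$ cost $O(1)$ gates each.

To share $\varepsilon$, consider one of its blocks $X\in\F_2^{b\times b}$, and let $T$ be the set of its at most $h$ nonzero rows. For each $\rho\in[b]$ choose uniform inputs $s_\rho,s'_\rho$ for $G$, equal if $\rho\notin T$ and independent otherwise. Choose a uniform $t\in\F_2^b$ and put $t':=t+1_T$. By Lemma~\ref{lem:rows}(1), sample a uniform $Y$ subject to
\[
(A_bY)_\rho=X_\rho+G(s_\rho)+G(s'_\rho)\qquad(\rho\in T).
\]
Here $A_b$ is the matrix of Assumption~\ref{as:lpn} with $b$ rows. Put $(s,t,Y)$ in $K$ and $(s',t',Y)$ in $K'$. The triple $(s,t,Y)$ expands to the block with rows
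\[
G(s_\rho)+t_\rho\,(A_bY)_\rho\qquad(\rho\in[b]).
\]
The two expansions sum to $X$. Expansion takes $O(b^2)$ gates per block. Sampling takes $b^{2-\theta}\poly(\lambda)$ gates per block, since it evaluates $G$ at most $2h$ times. We let $\Exp$ add the expansions of the two terms.

The strings $s'_\rho$ with $\rho\in T$ enter $K$ only through $G(s'_\rho)$. Replace these values by uniform strings. The right-hand side of the system for $Y$ becomes uniform. Its rows are independent by Lemma~\ref{lem:dual}, so $Y$ becomes uniform and independent of the rest of $K$. Thus $K$ is pseudorandom, and by symmetry so is $K'$. Finally, for a uniform key, every row of the expansion is masked by $G$ of an independent input. Hence $\Exp(K)$ is pseudorandom.
\end{proof}

\subsection{The protocol}

To \emph{reveal} a set of wires to their owners, each party $j$ announces $r_{j,w}$ to everybody, for each wire $w$ in the set that it does not own. Then, for each $j$, the parties use Theorem~\ref{thm:check} to check that $r_{j,w}$ equals the announced bit for all these $w$. Unused constraints are zero. The owner of $w$ can now compute $\mu_w$. Whenever a check rejects, all parties abort.

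\begin{enumerate}
\item \textbf{Seeds.} Party $i$ samples $(z_i,e_i)$ by Proposition~\ref{prop:masks}, computes $r_i$, and sends its seed to the referee. For each $i$, the referee runs a lookup at $\supp(e_i)$, in the table that gives for each wire the tuples $(w,u,v,A_u,A_v)$ of the gates reading it. It aborts if a seed is malformed, a lookup rejects, or some party affects more than $2\lambda$ gates in a block.

\item \textbf{Products.} For each ordered pair $i\ne j$, the referee applies Lemma~\ref{lem:products} and sends $K$ to $i$ and $K'$ to $j$. Party $i$ lets $c_i$ be the sum of $\pi^{ii}$ and the expansions of all its keys. Thus $\sum_ic_{i,w}=\mu_u\mu_v$ at each gate $w$.

\item \textbf{Inputs.} Reveal the input wires. The owner of each input wire $w$ then announces $m_w:=x_w+\mu_w$.

\item \textbf{Gates.} For each gate $w$ in order, party $i$ announces
\begin{equation}\label{eq:sigma}
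\sigma_{i,w}:=r_{i,w}+c_{i,w}+m_ur_{i,v}+m_vr_{i,u},
\end{equation}
and everybody sets $m_w:=1+m_um_v+\sum_i\sigma_{i,w}$.

\item \textbf{Verification.} Check the constraints~\eqref{eq:gate}, taking $Q_w=0$ at input wires. The label of every constraint $w$ also includes $m_w$.

\item \textbf{Outputs.} Reveal the output wires. The owner of $w$ outputs $m_w+\mu_w$.
\end{enumerate}

\begin{theorem}\label{thm:protocol}
Under Assumption~\ref{as:lpn}, this protocol securely evaluates the circuit. Its parties have size $O(N)$ and its referee is small.
\end{theorem}

\begin{proof}
There are $O(1)$ lookups, checks and pairs of keys. Sampling a seed takes $O(N)$ gates by Proposition~\ref{prop:masks} and Lemma~\ref{lem:rows}(3), and the remaining work is $O(1)$ per wire. This gives the size bounds. Summing~\eqref{eq:sigma} over $i$ gives
\begin{equation}\label{eq:sum}
1+m_um_v+\sum_i\sigma_{i,w}=1+(m_u+\mu_u)(m_v+\mu_v)+\mu_w .
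\end{equation}
So in an honest execution $m=x+\mu$, all checks accept, and the outputs are correct.

Now let $H\ne\emptyset$ be the set of honest parties and $I$ the set of corrupt ones. We change the experiment three times. Each change leaves the joint distribution of the adversary's view and the honest outputs indistinguishable.

\emph{First hybrid.} In Step 1, let the referee use the true records whenever no lookup rejects. In every check, let its verdict be the right-hand side of~\eqref{eq:ideal}. By Theorems~\ref{thm:lookup} and~\ref{thm:check}, the statistical change is $O(2^{-\lambda})$. The decision in Step 1 is now independent of the honest seeds, by Theorem~\ref{thm:lookup}(3) and because honest parties never affect too many gates. The honest parties' messages inside lookups and checks need no longer be computed.

\emph{Second hybrid.} Consider an ordered pair $(i,j)$ with exactly one corrupt member. The honest member's expansion equals $\pi^{ij}$ plus the expansion of the corrupt member's key. Compute it in this way, and then replace that key by a uniform string. For a pair of honest parties, replace the two expansions by $y$ and $y+\pi^{ij}$ with $y$ uniform. Both changes are indistinguishable by Lemma~\ref{lem:products}, applied after fixing the execution of Step 1. Pairs of corrupt parties are unchanged. The identity $\sum_ic_{i,w}=\mu_u\mu_v$ still holds, where for $i\in I$ we let $r_i$ and $c_i$ be the vectors prescribed by its seed and keys.

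\emph{Third hybrid.} An honest seed now enters the experiment only through $r_j$. By Proposition~\ref{prop:masks}(3), we may replace the $r_j$ with $j\in H$ by independent uniform vectors.

We finish by simulating the third hybrid perfectly. The simulator plays the referee, so it knows $r_i$ and $c_i$ for all $i\in I$. It generates the adversary's view of Steps 1 and 2 as in the hybrid. Throughout, it copies any aborts caused by withheld messages.

\emph{Announcements in Steps 3 and 4.} The simulator lets the honest parties announce independent uniform bits. This is the right distribution: the bit that $j\in H$ announces for wire $w$ is masked by $r_{j,w}$, on which no earlier message depends. The honest parties' labels are functions of the announcements, so the simulator knows them.

\emph{Verdicts.} The simulator computes $V$, and rejects if it fails. Suppose that $V$ holds. When wires are revealed, the constraints on honest parties hold, and the simulator can evaluate those on corrupt parties. In Step 5, all honest parties have the same vector $m$. Let $\hat\sigma_{i,w}$ be the bit that one fixed honest party received from $i\in I$, and let $\sigma_{i,w}$ be the value~\eqref{eq:sigma} prescribed for this $m$. By~\eqref{eq:sum},
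\[
Q_w(r)=\sum_{i\in I}(\hat\sigma_{i,w}+\sigma_{i,w}).
\]
The simulator knows the right-hand side. So it can compute every verdict.

\emph{Extracting inputs.} Suppose that Step 5 accepts. Then $x:=m+\mu$ is a correct evaluation of the circuit. Since the checks in Step 3 accepted, $x$ carries the true inputs on the honest parties' input wires. On an input wire $w$ with a corrupt owner, all honest $r_{j,w}$ were announced, so the simulator knows $x_w$. It submits these inputs to the ideal functionality and learns $x_w$ on the corrupt parties' output wires.

\emph{Announcements in Step 6.} Condition on the adversary's view, all announcements so far, and all coordinates of $r$ at non-output wires. Let $w$ be an output wire. Because of the vectors $y$ in the second hybrid, the bits $(c_{j,w})_{j\in H}$ are uniform subject to their sum. They remain so under the conditioning. Indeed, $c_{j,w}$ has appeared only in $\sigma_{j,w}$, masked by $r_{j,w}$, and no gate reads $w$. By~\eqref{eq:sigma}, the bits $(r_{j,w})_{j\in H}$ are therefore uniform subject to their sum, independently for different output wires. That sum is
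\[
\sum_{j\in H}r_{j,w}=m_w+x_w+\sum_{i\in I}r_{i,w}.
\]
If the owner of $w$ is corrupt, the simulator knows this value and samples accordingly. If the owner is honest, its bit is not announced, and the other bits are uniform.

The simulator computes the final verdicts as above. If they accept, the announced bits are correct, so every honest party that finishes outputs the correct $x_w$. The simulator lets exactly these parties receive their outputs from the ideal functionality.
\end{proof}

\section{Application to zero knowledge}\label{sec:zk}

When one party knows all wire values, no products need to be shared and OT is unnecessary. Since Theorem~\ref{thm:check} holds for arbitrary seeds and unbounded cheaters, we also get statistical soundness.

\begin{theorem}\label{thm:zk}
Suppose that Assumption~\ref{as:lpn} holds, and let $C$ be a Boolean circuit of size $S\le\lambda^{O(1)}$. For a common input $\xi$, the statement ``$C(\xi,y)=1$ for some $y$'' has a computational zero-knowledge proof with perfect completeness and soundness error $O(2^{-\lambda})$ against unbounded provers. The verifier, and the prover given a witness, are circuits of size $O(S)+\poly(\lambda)$.
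\end{theorem}

\begin{proof}
The assumption implies one-way functions, so Theorem~\ref{thm:generic}(2) applies. The prover is party 1. The verifier is party 2, with the zero seed, so that $\mu=r_1$. The prover samples a seed by Proposition~\ref{prop:masks} and commits to it. It then sends $m=x+\mu$, where $x$ is the evaluation of the circuit.

Consider the constraints~\eqref{eq:gate}, with $m_w+\mu_w$ replaced by $1$ at the output gate, together with $m_w+\mu_w+\xi_w=0$ at the public input wires. The parties run the check of Theorem~\ref{thm:check} on these constraints as follows. The verifier tosses the referee's coins. Whenever party 1 would send a message to the referee, the prover commits to it. The messages of party 2 depend only on $\xi$, $m$ and the coins, so both sides compute them. Finally, the prover shows with the generic zero-knowledge proof that its commitments open to values that make the referee accept. This last statement has a circuit of size $Nb^{-\theta}\poly(\lambda)$, so the total cost is $O(N)$.

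Completeness follows from Theorem~\ref{thm:check}(1). For soundness, except with probability $2^{-\lambda}$ each commitment has at most one opening; treat those with none as zero. The prover then defines a corrupt party 1 in Theorem~\ref{thm:check}. If the statement is false, some constraint fails whatever $m$ and the seed are. So the referee rejects except with probability $O(2^{-\lambda})$. In that case the final proof is accepted with probability at most $2^{-\lambda}$.

The simulator sends a uniform $m$, commits to zeros, and simulates the final proof. To compare it with a real execution, note that the final statement is true for every choice of coins. So we may first simulate its proof. The openings are then unused, so we may replace the committed values by zeros. The seed now appears only in $m$, which is pseudorandom by Proposition~\ref{prop:masks}(3).
\end{proof}

\appendix
\section{Deferred proofs}\label{sec:deferred}

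\begin{proof}[Proof of Lemma~\ref{lem:rows}]
Write $W:=A_\ell$, and let $D$ be the diagonal matrix with ones at $T$. Selecting $W_T$ from a hardwired copy of $W$, and computing the diagonal of $D$, take $\ell\,k(\ell)\poly(\lambda)$ gates. Since $h\le\ell^\theta/4$, Lemma~\ref{lem:dual} shows that $W_T$ has full row rank. Gaussian elimination finds a matrix $R$ with $W_TR=\mathrm{Id}$ using $k(\ell)\poly(\lambda)$ gates.
\begin{enumerate}
\item Choose a uniform $Y_0$ and output $Y=Y_0+R(X_T+W_TY_0)$. This is an affine projection onto the solution space, so $Y$ is a uniform solution. The cost is $\ell\,k(\ell)\poly(\lambda)=\ell^{2-\theta}\poly(\lambda)$, which is $O(\ell^2)$.
\item Output $DW(RX_T)$. Multiplying by the sparse matrices $W$ and $D$ takes $O(\ell^2)$ gates.
\item Compute $W^\top DX=W_T^\top X_T$ with $O(\ell^2)$ gates, and multiply by $R^\top$ to get $X_T$. To list a light vector, take $\ell=b$. In each block, find the nonzero rows by taking ORs, extract them, and list their ones with $b\cdot\poly(\lambda)$ further gates.\qedhere
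\end{enumerate}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prg}]
Let $\ell:=\lfloor M^{\theta/2}\rfloor$. We sample $\lceil M/\ell^2\rceil=O(M^{1-\theta})$ independent $\ell\times\ell$ arrays and discard the excess bits. The number of ones in an array has mean at most $1$, so it exceeds $\lambda$ with probability at most $1/(\lambda+1)!\le2^{-\lambda}$. Draw this number from a hardwired table of probabilities, and then draw that many distinct uniform positions. Up to error $O(2^{-\lambda})$, this takes $\poly(\lambda)$ gates and random bits. Write out the nonzero rows with $\ell\cdot\poly(\lambda)$ gates, and apply Lemma~\ref{lem:rows}(2).

The input of $G$ consists of $z\in\F_2^{k(b)}$ and the random bits used to sample $e$ for $M=b$. Its output is $A_bz+e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:masks}]
We first increase the stretch by composition. Let $M_0:=N/B$ and $M_{j+1}:=k(M_j)$, and let $L=O(1)$ be the first index with $M_L\le N^{1/8}$. Start from a uniform $y_L\in\F_2^{M_L}$. For $j=L-1,\dots,0$ put
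\[
y_j:=A_{M_j}y_{j+1}+f_j,\qquad f_j\sim\Ber(M_j^{-\theta})^{M_j}.
\]
By $L$ applications of Assumption~\ref{as:lpn}, $y_0$ is pseudorandom. We have $y_0=A'y_L+f$, where $A':=A_{M_0}\cdots A_{M_{L-1}}$ has at most $d^L$ ones per row.

Each coordinate of $f$ is a sum of at most $Ld^L$ noise bits. It is therefore nonzero with probability at most $Ld^LN^{-\theta/8}\le1/(2B)$, using $B\le N^{\theta/10}$. By Lemma~\ref{lem:prg}, $f$ can be sampled with $O(N/B)$ gates and negligible error.

Next, $d^LB\le M_j^\theta/4$ for all $j<L$. Multiplication by $A_{M_j}^\top$ increases weight by a factor of at most $d$. So by Lemma~\ref{lem:dual}, a nonzero vector of weight at most $B$ stays nonzero as we apply $A_{M_0}^\top,\dots,A_{M_{L-1}}^\top$ in turn. Thus any $B$ rows of $A'$ are independent.

The coordinates of $f$ are correlated, so we spread independent copies over the wires. Each wire shares a set of $\cS$ with fewer than $6B$ others. Greedily colour the wires with $6B$ colours so that no set of $\cS$ repeats a colour. Cut the colour classes into at most $7B$ pieces in total, each of size at most $N/B$. Give each piece an independent copy of $(y_L,f)$, and assign its wires to distinct coordinates of that copy.

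This defines $A$, $z$ and $e$, with $n\le7BN^{1/8}\le N^{1/4}$ and total cost $O(N)$. Up to the order of its rows, $A$ is block diagonal, and its blocks consist of rows of $A'$. This gives property 1. A hybrid argument over the copies gives property 3.

Within a set of $\cS$, the bits of $e$ are independent and their means sum to at most $1$. So more than $\lambda$ of them are ones with probability at most $2^{-\lambda}$. The sampler counts the ones in every set, using $O(N)$ gates in all, and replaces $e$ by zero if some count exceeds $\lambda$. This happens with negligible probability and ensures property 2.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:table}]
First consider a single query to an array with $J$ entries. Decode the index into its indicator vector with $O(J)$ gates. Since $\log N=O(\log b)$, each entry splits into $O(1)$ chunks of $\lceil\frac12\log b\rceil$ bits. For a given chunk and each of its $O(\sqrt b)$ possible values, take the OR of the indicator bits of the entries having that value. This uses each indicator bit once. Each bit of the chunk is an OR of some of the results. So one query costs $O(J+\sqrt b\log b)$ gates.

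For $h$ queries, let $\mathbb K$ be the field of order $4h$, and fix $U\subseteq\mathbb K$ of size $h$. View the entries as vectors over $\mathbb K$, indexed by $U\times U\times[J]$ with $J=O(b/h^2)$. For $j\in[J]$, let $\Phi_j$ be the vector-valued bivariate polynomial, of degree less than $h$ in each variable, whose value at $(x,y)\in U^2$ is entry $(x,y,j)$. For each of the $16h^2$ points $(x,y)\in\mathbb K^2$, build a single-query circuit for the array $(\Phi_j(x,y))_{j\in[J]}$.

Given queries $(x_i,y_i,j_i)$ for $i\in[h]$, draw a line through each $(x_i,y_i)$, using $h$ distinct slopes. Two of these lines meet in one point, so each line has more than $3h$ points that lie on no other. Query index $j_i$ at these points of line $i$. The restriction of $\Phi_{j_i}$ to the line has degree at most $2h-2$, so interpolation recovers $\Phi_{j_i}(x_i,y_i)$.

Each single-query circuit is used at most once, and routing and interpolation take $\poly(\lambda)$ gates. The total size is $O(h^2J)+\sqrt b\,\poly(\lambda)=O(b)$.
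\end{proof}

\end{document}
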